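\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newcommand\F{\mathbb{F}}
\newcommand\Fb{\overline{\mathbb{F}}}
\newcommand\Ql{\overline{\mathbb{Q}}_\ell}
\newcommand\m{\mathfrak{m}}
\newcommand\dd{\mathfrak{d}}
\newcommand\OO{\mathcal{O}}
\DeclareMathOperator\Cl{Cl}
\DeclareMathOperator\Pic{Pic}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\tr{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Main Theorem}
\newtheorem*{Th}{Theorem}

\begin{document}
\title{Chebotarev's Theorem and Short Intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a geometric Galois extension of $\F_q(T)$ with group $G$, we prove that the Chebotarev density theorem holds with a power saving in every interval of length $x^\epsilon$, as long as $q$ is sufficiently large in terms of $|G|$ and $\epsilon$. The field $\F_q$ is fixed, and there is no restriction on the characteristic or the ramification. The Riemann hypothesis gives such a result for $\epsilon>\frac12$, while the theorem of Bary-Soroker, Gorodetsky, Karidi, and Sawin for smaller $\epsilon$ requires $q\to\infty$ and a tameness condition at infinity. We also prove versions for arithmetic progressions and for divisor classes on curves of large genus.
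\end{abstract}
\maketitle

\section{Introduction}

One of the basic open questions about the Chebotarev density theorem is how short an interval can be before the theorem stops being true. Let $E/\mathbb Q$ be a Galois extension with group $G$, and let $\Gamma\subset G$ be a conjugacy class. One expects that
$$\#\{x<p\leq x+y:\ \mathrm{Frob}_p\in\Gamma\}\sim\frac{|\Gamma|}{|G|}\cdot\frac{y}{\log x}$$
whenever $x^\epsilon\leq y\leq x$. Balog and Ono \cite{BO} proved this for
$$y\geq x^{1-c},$$
where $c>0$ depends on the degree of $E$. If one assumes the generalized Riemann hypothesis, the work of Lagarias and Odlyzko \cite{LO} allows
$$y\geq x^{\frac12+\epsilon}.$$
Even under that hypothesis, no exponent below $\frac12$ is known.

\section{Introduction: Function Fields}

The same question can be asked over $\F_q(T)$, where $q$ is a power of a prime $p$. For a monic polynomial $f_0$ of degree $n$ and for $1\leq h\leq n$, the interval of length $q^h$ around $f_0$ is
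$$I(f_0,h)=\{f\in\F_q[T]:\ \deg(f-f_0)<h\}.$$
Thus $q^n$ plays the role of $x$. Let $E/\F_q(T)$ be a Galois extension with group $G$. We always assume that it is \textit{geometric}, meaning that its field of constants is $\F_q$. We write $\pi(f_0,h,\Gamma)$ for the number of unramified primes in $I(f_0,h)$ whose Frobenius class is $\Gamma$.

Here the Riemann hypothesis is a theorem of Weil \cite{We}. It gives an asymptotic formula for $\pi(f_0,h,\Gamma)$ when
$$h\geq\left(\tfrac12+\epsilon\right)n.$$
Shorter intervals have been reached by fixing $n$ and letting $q$ grow. This was done for trivial $G$ by Bank, Bary-Soroker, and Rosenzweig \cite{BBR}, and on more general curves by Bank and Foster \cite{BF}. For arbitrary $G$ we have the following result from \cite{BGKS}, which we state in a slightly simplified form:

\begin{Th} (Bary-Soroker, Gorodetsky, Karidi, and Sawin 2020)
If $E$ is tamely ramified at infinity and $4\leq h\leq n$, then
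$$\pi(f_0,h,\Gamma)=\frac{|\Gamma|}{|G|}\cdot\frac{q^h}{n}\left(1+O(q^{-\frac12})\right),$$
where the constant depends on $n$, $|G|$, and the genus of $E$.
\end{Th}

Because the constant depends on $n$, this gives no information when $q$ is fixed and $n\to\infty$, which is the direct analogue of the problem over $\mathbb Q$.

For fixed $q$, there has been a good deal of progress on questions that do not involve a Galois extension. Sawin \cite{Sa1} treated divisor functions in very short intervals, although the constant in his estimate for primes grows faster than exponentially with $n$. Sawin and Shusterman \cite{SS} passed the square-root barrier for primes in progressions over certain fields, and Sawin \cite{Sa2} obtained a level of distribution close to 1 for squarefree moduli when $q$ is large. It is natural to ask whether Chebotarev's theorem in short intervals can also be proven over a fixed field. We show that it can.

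\section{Main Result}

If wild ramification is allowed, there is one obstruction to equidistribution. Let $E_0$ be the largest abelian subextension of $E$ whose conductor divides $(n-h+1)\infty$. By class field theory, the Artin symbol in $E_0$ is constant on $I(f_0,h)$. We therefore put
$$\Delta=\begin{cases}|\Gamma|/[E:E_0]&\text{if $\Gamma$ restricts to the Artin symbol of $f_0$ in $E_0$,}\\ 0&\text{otherwise.}\end{cases}$$
If $E$ is tamely ramified at infinity, then $E_0=\F_q(T)$ and $\Delta=|\Gamma|/|G|$.

\begin{mainthm}
Fix $0<\epsilon<1$, and let $E/\F_q(T)$ be a geometric Galois extension with group $G$. Assume that
$$q\geq 2^{10^5|G|/\epsilon}.$$
Let $n$ be sufficiently large in terms of $E$ and $\epsilon$. Then for every monic $f_0$ of degree $n$, every $h$ with $\epsilon n\leq h\leq n$, and every $\Gamma$,
$$\pi(f_0,h,\Gamma)=\left(\Delta+O\left(q^{-\epsilon n/200}\right)\right)\frac{q^h}{n},$$
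where the implied constant is at most 1.
\end{mainthm}

We will deduce this from an estimate for ray classes on an arbitrary curve. Let $\varpi:Y\to C$ be a Galois cover of smooth, projective, geometrically connected curves over $\F_q$. Let $G$ be its group, $d=|G|$ its degree, $\dd$ its different, and $g$ the genus of $C$.

For an effective divisor $\m\neq0$ on $C$, let $\Cl_\m$ be the group of divisors prime to $\m$ modulo the divisors of functions that are $1$ mod $\m$. Let $\Cl^0_\m$ be its subgroup of degree zero. For $c\in\Cl_\m$, let $\pi(c,\Gamma)$ be the number of unramified primes in $c$ with Frobenius class $\Gamma$. Let $\mathcal X_\m$ be the set of one-dimensional characters of $G$ whose conductor divides $\m$. These are also characters of $\Cl_\m$, so we can define
$$\Delta(c,\Gamma)=\frac{|\Gamma|}{|G|}\sum_{\chi\in\mathcal X_\m}\overline{\chi(\Gamma)}\chi(c).$$

We need two more definitions. First, $\m^\sharp$ is obtained from $\m$ by adding 1 to each positive multiplicity that is divisible by $p$. Second, a line bundle $N$ on $C$ is \textit{$k$-nonspecial} if $H^1(N(-A))=0$ for every effective divisor $A$ of degree at most $k$ over the algebraic closure $\Fb$. In that case the global sections of $N$ surject onto the sections of $N|_A$ for every such $A$.

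\begin{mainthm}
Let $c\in\Cl_\m$ have degree $n$, and let $L$ be its line bundle. Assume that $L(-\m^\sharp)$ is $k$-nonspecial for an integer $k\geq\max(40,4\deg\dd)$. Then
$$\Big|\,n\,|\Cl^0_\m|\,\pi(c,\Gamma)-\Delta(c,\Gamma)\,q^n\Big|\leq 2^{360dn}\,q^{\,n+1-k/40}.$$
\end{mainthm}

This has two further consequences. In the first, $M^\sharp$ is the product of $M$ and the primes that divide $M$ to a positive power divisible by $p$.

\begin{corollary}\label{prog}
Let $\epsilon$, $E$, $q$, and $n$ be as in Main Theorem 1. If $\deg M^\sharp\leq(1-\epsilon)n$ and $(a,M)=1$, then the number of monic primes $P\equiv a\pmod M$ of degree $n$ with Frobenius class $\Gamma$ is
$$\left(\Delta(c,\Gamma)+O\left(q^{-\epsilon n/200}\right)\right)\frac{q^n}{n\,\phi(M)},$$
where $c$ is the corresponding ray class mod $M\infty$.
\end{corollary}

\begin{corollary}\label{class}
Let $0<\epsilon<1$, let $q\geq2^{10^5/\epsilon}$, and let $n$ be sufficiently large in terms of $\epsilon$. On a curve $C/\F_q$ of any genus, every $\lceil\epsilon n\rceil$-nonspecial divisor class of degree $n$ contains
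$$\left(1+O\left(q^{-\epsilon n/200}\right)\right)\frac{q^n}{n\,|\Pic^0(C)(\F_q)|}$$
prime divisors.
\end{corollary}

We note that the Riemann hypothesis gives the latter asymptotic for an individual class only when $n$ exceeds roughly $2g$. The classes that fail to be $k$-nonspecial lie in a subvariety of $\Pic^n(C)$ of dimension at most $2g-2-n+2k$, and this is a proper subvariety as soon as $n\geq g+2k$.

\section{Methods}

Fix a prime $\ell\neq p$ and an isomorphism $\Ql\cong\mathbb C$. All sheaves will be constructible $\Ql$-sheaves. Besides Weil's theorem, proper base change, and the trace formula, we use four known results. The first is a case of \cite[Theorem 12]{Ka}.

\begin{theorem}\label{katz} (Katz 2001)
If $W\subset\mathbb A^N_{\Fb}$ is defined by $r$ equations of degree at most 2, then
$$\sum_i\dim H^i_c(W,\Ql)\leq3\cdot4^{N+r}.$$
\end{theorem}

The second is \cite[3.3.1 and 3.4.1]{De2}.

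\begin{theorem}\label{weil2} (Deligne 1980)
Let $f:X\to B$ be a morphism of varieties over $\F_q$, and let $K$ be a sheaf that is pointwise pure of weight 0. Then $R^if_!K$ is mixed of weights at most $i$. If it is lisse and $B$ is smooth, then its irreducible constituents are pure.
\end{theorem}

In the third, part (i) is \cite[Th.\ finitude, 2.16]{De1} combined with smooth base change, and part (ii) is the right exactness of nearby cycles \cite[4.4.2]{BBD}.

\begin{theorem}\label{cycles}
(i) Let $X'\to Z\times B$ be a smooth morphism of varieties over $\Fb$. Then $X'\to B$ is universally locally acyclic for every sheaf pulled back from $Z$.

(ii) Let $K$ be a sheaf on a scheme of finite type over a strictly henselian trait, with generic fiber of dimension $h$. Then the support of the nearby cycles sheaf $R^i\Psi K$ has dimension at most $h-i$.
\end{theorem}

The fourth is \cite[Theorem 1.12]{Ar}.

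\begin{theorem}\label{artin} (Artin 1969)
Let $\xi$ be a closed point of a variety $X$ over $\Fb$. Suppose that a functor locally of finite presentation over $X$ has a point over the completed local ring at $\xi$. Then it has a point over an \'etale neighborhood of $\xi$ that agrees with the given one to first order.
\end{theorem}

The effective divisors in a ray class form an affine space, and the number of primes among them is a trace of Frobenius on the cohomology of certain sheaves. We let the class move in a family and show that the top part of this cohomology is lisse. Once this is known, it suffices to understand the average class over large extensions of $\F_q$, and Weil's theorem is strong enough for that.

The idea of controlling top cohomology through the support of vanishing cycles appears in Katz's appendix to \cite{Ho}, and it was applied to short sums in \cite{Sa1} and \cite{SS}. The difficulty in our setting lies at the boundary of the affine space. There, most of the points of the divisor collide at $\m$, where the cover may be wildly ramified. We do not compute the monodromy of this collision. Instead, we show that after a change of local coordinate it depends on only a few Taylor coefficients, and that these can be varied freely within a single class.

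\section{Remarks}

We have made no attempt to optimize the constants. Some lower bound on $q$ is built into the method, since the Betti numbers are only bounded exponentially in $n$. In particular, we do not settle the problem for small fields such as $\F_2$, and a given $q$ does not cover every $G$ and $\epsilon$ at once.

The passage from $\m$ to $\m^\sharp$ costs at most one degree for an interval and nothing for a squarefree modulus. In general $\deg M^\sharp\leq(1+\frac1p)\deg M$, so Corollary \ref{prog} applies to every modulus with
$$\deg M\leq\frac{p}{p+1}(1-\epsilon)n.$$
For small $\epsilon$, this is beyond the range of the Riemann hypothesis in every characteristic.

\section{Outline}

After the preparations in Sections \ref{adjust} and \ref{sheaves}, the proof has three parts.

1.) In Section \ref{betti}, we bound the Betti numbers. The exterior powers that detect primes all occur in the cohomology of one torus bundle, and this bundle can be described by $O(dn)$ quadratic equations.

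2.) In Sections \ref{coord} through \ref{top}, we show that the family is locally a product outside a set of large codimension. This makes the top cohomology lisse.

3.) In Section \ref{sum}, we use Weil's theorem to show that the constituents of large weight cancel against the main term. The remaining constituents are then estimated trivially.

The applications are deduced in Section \ref{apps}.

\section{Adjusting the Modulus}\label{adjust}

To begin, we note that it is enough to prove Main Theorem 2 when $\m=\m^\sharp$. Indeed, $c$ is the union of the classes $c'\in\Cl_{\m^\sharp}$ above it, and all of these have line bundle $L$. The average of $\chi(c')$ vanishes unless the conductor of $\chi$ divides $\m$. So the estimate for $c$ is the average of the estimates for the $c'$.

From now on, then, \textit{every multiplicity of $\m$ is prime to $p$}. We write $|\m|$ for the support of $\m$, and we let
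$$h=\dim H^0(L(-\m))=n-\deg\m-g+1,\qquad\kappa=\lfloor k/20\rfloor.$$
Since $k\leq h\leq n$, we have
\begin{equation}\label{sizes}
g+\deg\m\leq n,\qquad\deg\dd\leq n/4,\qquad2\leq\kappa\leq h.
\end{equation}
In particular, every prime of degree $n$ is unramified, over $\F_q$ and over any finite extension.

Let $\rho$ be an irreducible representation of $G$. For a power $Q$ of $q$, let $J(Q)$ be the order of $\Cl^0_\m$ for the curve $C_{\F_Q}$. For a ray class $c'$ of degree $n$ on that curve, define
$$S_Q(c')=nJ(Q)\sum_{P\in c'}\tr\rho(\mathrm{Frob}_P)-\mathbf 1_{\rho=1}Q^n,$$
where the sum is over primes. Our goal will be to show the following:

\begin{theorem}\label{onerep}
If $\rho$ is trivial or $\rho\notin\mathcal X_\m$, then
$$|S_q(c)|\leq2^{359dn}q^{\,n+1-k/40}.$$
\end{theorem}

This implies Main Theorem 2. The indicator function of $\Gamma$ is
$$\frac{|\Gamma|}{|G|}\sum_\rho\overline{\tr\rho(\Gamma)}\,\tr\rho,$$
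and the absolute values of the coefficients add up to at most $d\leq2^{dn}$. A character in $\mathcal X_\m$ is constant on $c$, so its sum is a multiple of the sum for the trivial representation. These characters together give the main term $\Delta(c,\Gamma)q^n$.

\section{The Sheaves $K_a$}\label{sheaves}

Let $B$ be the set of effective divisors $D_0$ of degree $n$ on $C\setminus|\m|$ for which $\OO(D_0-\m)$ is $k$-nonspecial. By semicontinuity and the properness of $\mathrm{Sym}^kC$, this is an open subvariety of $\mathrm{Sym}^n(C\setminus|\m|)$. Since $H^1(L(-\m))=0$, the class $c$ contains an effective divisor, and this is a point of $B(\F_q)$. So $B$ is smooth and geometrically connected of dimension $n$.

The spaces $H^0(\OO(D_0-\m))$ form a vector bundle $\mathcal V$ of rank $h$ on $B$. Let
$$f:X\to B$$
be the bundle of lines in $\OO\oplus\mathcal V$. We write its points as $(D_0,[z:\varphi])$. At such a point, $z+\varphi$ is a nonzero section of $\OO(D_0)$, and we let $D$ be its divisor of zeros. The points with $z=1$ correspond bijectively to the effective divisors in the ray class of $D_0$.

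Let $\mathcal D\subset C\times X$ be the universal divisor $D$, and let
$$\mathcal Y=Y\times_C\mathcal D.$$
This is finite and flat of degree $dn$ over $X$, and $G$ acts on it. Let $U\subset X$ be the open set where $z\neq0$ and $\mathcal Y$ is \'etale. The second condition says that $D$ is reduced and avoids the branch points. Over $U$, the group $G$ acts freely on $\mathcal Y$ with quotient $\mathcal D$.

Let $\mathcal P$ be the pushforward of $\Ql$ from $\mathcal Y_U$ to $U$. Let $\mathcal P_\rho$ be the pushforward from $\mathcal D_U$ of the local system attached to $\rho$, normalized to have trace $\tr\rho(\mathrm{Frob}_P)$ at a prime $P$. Its stalk is a direct sum $\bigoplus_{x\in D}\rho_x$. Both $\mathcal P_\rho$ and $\mathcal P_1$ are direct summands of $\mathcal P$.

Inside $\bigwedge^n\mathcal P_\rho$, let $\mathcal N$ be the direct summand spanned by the wedge products that take one vector from each $\rho_x$. For $0\leq a\leq n$, we define
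$$K_a=\text{the extension by zero of }\ \mathcal N\otimes{\textstyle\bigwedge^a}\mathcal P_1\ \text{ from $U$ to $X$},$$
and we put $\mathcal F_{a,i}=R^if_*K_a$. The sheaf $K_a$ has finite monodromy on $U$, so it is pointwise pure of weight 0.

Note that $K_a$ was built only from the $G$-scheme $\mathcal Y$ and the locus $z=0$, by a construction that commutes with base change. We will use this in Section \ref{ordinary}.

The next lemma is a twisted form of the familiar expansion of the von Mangoldt function in exterior powers (see \cite{Ro} or \cite{Sa1}).

\begin{lemma}\label{trace}
If $b\in B(\F_Q)$ lies in the ray class $c'$, then
$$n\sum_{P\in c'}\tr\rho(\mathrm{Frob}_P)=\sum_{a,i}(-1)^{n+a+i}\,a\,\tr(\mathrm{Frob}_b\mid\mathcal F_{a,i}).$$
\end{lemma}
\begin{proof}
At an $\F_Q$-point of $U$ with divisor $D$, we have
$$\sum_a(-u)^a\tr\left(\mathrm{Frob}\mid{\textstyle\bigwedge^a}\mathcal P_1\right)=\prod_{P\leq D}(1-u^{\deg P}).$$
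The derivative at $u=1$ is $-n$ if $D$ is prime and 0 otherwise. If $D$ is prime, Frobenius permutes the $\rho_x$ in an $n$-cycle, so its trace on $\mathcal N$ is $(-1)^{n-1}\tr\rho(\mathrm{Frob}_D)$. Every prime in $c'$ gives a point of $U$, so the lemma follows from the trace formula on the fiber over $b$.
\end{proof}

\section{The Betti Numbers}\label{betti}

In this section and the next three, we work over $\Fb$.

\begin{lemma}\label{bettibound}
For every closed point $b\in B$,
$$\sum_{a,i}\dim(\mathcal F_{a,i})_b\leq2^{356dn}.$$
\end{lemma}
\begin{proof}
Let $U_b$ be the fiber of $U$. The sheaf $\bigoplus_a\mathcal N\otimes\bigwedge^a\mathcal P_1$ is a direct summand of the exterior algebra of $\mathcal P\oplus\mathcal P$, so it suffices to bound the compactly supported cohomology of that algebra on $U_b$.

Let $\psi:\mathbb T\to U_b$ be the torus whose points over $D$ are the pairs of invertible functions on $\varpi^*D$. It has rank $r=2dn$. The groups $H^1_c(\mathbb G_m)$ and $H^2_c(\mathbb G_m)$ are one-dimensional, so the K\"unneth formula and its sign rule give
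$$R^{r+j}\psi_!\Ql\cong{\textstyle\bigwedge^{r-j}}(\mathcal P\oplus\mathcal P)\qquad(0\leq j\leq r).$$
The squaring map of $\mathbb T$ acts on this sheaf by $2^j$. These scalars are distinct, so the Leray spectral sequence degenerates (this is Lieberman's trick). It is therefore enough to bound $\sum_i\dim H^i_c(\mathbb T,\Ql)$.

Let $N=\varpi^*\OO(D_0)$, and let $\sigma$ be the pullback of the section $1+\varphi$. Since $\OO(D_0)$ has no base points, we can fix two sections $\sigma_0,\sigma_1$ of $N$ with no common zero. The Wronskians
$$[\sigma,\sigma_j]=\sigma_j\,d\sigma-\sigma\,d\sigma_j\in H^0(N^2\otimes\Omega_Y)$$
both vanish at a zero of $\sigma$ exactly when that zero is multiple.

Next, choose a multiple $H$ of $\varpi^*\m$ with $9dn<\deg H\leq10dn$. The section $1$ of $\OO(H)$ has no zero in common with $\sigma$. Let $W$ be the variety defined by
\begin{gather*}
v_0[\sigma,\sigma_0]+v_1[\sigma,\sigma_1]+v_2\sigma=1,\\
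x_1y_1+u_1\sigma=1,\qquad x_2y_2+u_2\sigma=1,
\end{gather*}
in the unknowns $\varphi$ and
\begin{gather*}
v_0,v_1\in H^0(N^{-2}\otimes\Omega_Y^{-1}(H)),\qquad v_2\in H^0(N^{-1}(H)),\\
x_j,y_j\in H^0(\OO(H)),\qquad u_j\in H^0(N^{-1}(2H)).
\end{gather*}

By (\ref{sizes}) and Riemann-Hurwitz, $\deg\Omega_Y\leq3dn$. So both $N^{-3}\otimes\Omega_Y^{-1}(H)$ and $N^{-1}(H)$ have degree greater than $\deg\Omega_Y$, and their $H^1$ vanishes. This means that $v_0,v_1,x_j,y_j$ can have arbitrary restrictions to $\varpi^*D$. Hence the first equation is solvable exactly when $\varpi^*D$ is reduced, and the other two say that $x_j$ and $y_j$ restrict to mutually inverse units. It follows that $W$ is a torsor under a vector bundle over $\mathbb T$, and so $W$ and $\mathbb T$ have the same total Betti number.

All of the equations have degree at most 2. There are at most $n+11(\deg H+1)$ scalar unknowns and at most $5(\deg H+1)$ scalar equations, for a total of at most $177dn$. Theorem \ref{katz} now gives the bound $3\cdot4^{177dn}\leq2^{356dn}$.
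\end{proof}

\section{Changing the Coordinate}\label{coord}

Let $R$ be a complete noetherian local $\Fb$-algebra with residue field $\Fb$. Our first lemma is a variant of Tougeron's finite determinacy argument \cite{To}. What matters for us is that the number of coefficients retained does not depend on $m$.

\begin{lemma}\label{determine}
Let $m,\lambda\geq1$ and $\gamma\in R[[t]]$. Put $w=m\gamma+t\gamma'$, and assume that the image of $w$ in $\Fb[[t]]$ has finite order $\nu$. By Weierstrass division, write
$$\gamma=\gamma_0+t^\lambda w^2\eta,\qquad\gamma_0\in R[t],\quad\deg\gamma_0<\lambda+2\nu.$$

(i) There is an $R$-automorphism $\theta$ of $R[[t]]$ with $\theta(t)\equiv t\pmod{t^{\lambda+1}}$ and $\theta(t^m\gamma)=t^m\gamma_0$.

(ii) Let a dot denote the derivative along a tangent vector at the closed point of $\Spec R$. Then $\dot\gamma_0$ is obtained from $\dot\gamma$ mod $t^{\lambda+2\nu}$ by a linear automorphism of $\Fb[t]/(t^{\lambda+2\nu})$ that does not depend on the tangent vector.
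\end{lemma}
\begin{proof}
Substituting $t(1+v)$ for $t$ turns $t^m\gamma$ into
$$t^m\left(\gamma+wv+v^2\Theta(t,v)\right)$$
for some $\Theta\in R[[t,v]]$. If we take $v=t^\lambda wu$, this equals $t^m\gamma_0$ as long as
$$u=-\eta-t^\lambda u^2\,\Theta(t,t^\lambda wu).$$
The right side is a $t$-adic contraction in $u\in R[[t]]$, so there is a solution. This proves (i).

For (ii), we differentiate the division identity to find that
$$\dot\gamma_0\equiv\dot\gamma-2t^\lambda w\eta\,(m\dot\gamma+t\dot\gamma')\pmod{t^{\lambda+2\nu}}.$$
The second term raises the order in $t$, so the map is unipotent.
\end{proof}

We also need the change of coordinate to respect the cover. Let $x\in C(\Fb)$ have local parameter $t$, and let $\delta_x$ be the multiplicity of $\dd$ at a point above $x$. The following is a version of Krasner's lemma in families.

\begin{lemma}\label{lift}
Every $R$-automorphism $\theta$ of $R[[t]]$ with $\theta(t)\equiv t\pmod{t^{\delta_x+2}}$ lifts to a $G$-equivariant automorphism of $Y\times_C\Spec R[[t]]$.
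\end{lemma}
\begin{proof}
The cover is induced from the action of an inertia group $G_0$ on $R[[\tau]]$. If $G_0$ is trivial, there is nothing to prove. Otherwise $\delta=\delta_x\geq1$ and $t=F(\tau)$, where $F\in\Fb[[\tau]]$ has order at least 2 and $F'$ has order $\delta$. By Taylor's formula,
$$F(\tau+\tau^{\delta+1}u)=F(\tau)+\tau^{2\delta+1}\left(u_0u+\tau u^2\,\Theta(\tau,\tau^{\delta+1}u)\right),$$
where $u_0=F'(\tau)/\tau^\delta$ is a unit and $\Theta$ is a power series. Since $\tau^{2\delta+1}$ divides $\theta(t)-t$, the contraction principle gives exactly one $u\in R[[\tau]]$ for which this equals $\theta(t)$.

So $\theta$ has exactly one lift to $R[[\tau]]$ that is the identity mod $\tau^{\delta+1}$, and this lift is an automorphism. Its conjugates under $G_0$ have the same properties, so it commutes with $G_0$. Inducing to $G$ completes the proof.
\end{proof}

\section{Ordinary Points}\label{ordinary}

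Fix a local parameter $t$ at each point of $|\m|$. Let $\xi=(D_0,[z:\varphi])$ be a closed point of $X$, and write $D=\sum e_xx$. If $x$ has multiplicity $m>0$ in $\m$, then $\varphi=t^m\gamma$ near $x$, and we let
$$\nu_x=\mathrm{ord}_t(m\gamma+t\gamma'),$$
which may be infinite. We call $\xi$ \textit{ordinary} if
\begin{equation}\label{ord1}
\sum_{x\notin|\m|}\lfloor e_x/2\rfloor<\kappa
\end{equation}
and if, in the case $z=0$, we also have
\begin{equation}\label{ord2}
\sum_{x\in|\m|}\nu_x<2\kappa.
\end{equation}

\begin{lemma}\label{small}
In the fiber of $X$ over a closed point of $B$, the points that are not ordinary lie in a closed set of dimension at most $h-\kappa$.
\end{lemma}
\begin{proof}
If (\ref{ord1}) fails, then $D\geq2A$ for some effective divisor $A$ of degree $\kappa$ on $C\setminus|\m|$. Since $2\kappa\leq k$, each $A$ imposes $2\kappa$ independent linear conditions. The divisors $A$ form a family of dimension $\kappa$, so these points lie in a set of dimension at most $h-\kappa$.

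If (\ref{ord2}) fails, choose $0\leq\nu_x'\leq\nu_x$ with $\sum\nu_x'=2\kappa$. There are finitely many possible tuples $(\nu_x')$. The coefficient of $t^j$ in $m\gamma+t\gamma'$ is $m+j$ times that of $\gamma$. As $p\nmid m$, at least half of the $j$ with $0\leq j<\nu_x'$ have $p\nmid m+j$. So at least $\kappa$ specified Taylor coefficients of $\varphi$ vanish. These conditions are independent, again because $2\kappa\leq k$.
\end{proof}

We can now prove the key local statement.

\begin{lemma}\label{product}
Every ordinary point $\xi$ has an \'etale neighborhood on which $f$ is universally locally acyclic for all of the $K_a$.
\end{lemma}
\begin{proof}
First, we normalize the homogeneous coordinates near $\xi$. If $z(\xi)\neq0$, we set $z=1$. If $z(\xi)=0$, we choose a point $x_0$ outside $\m$, $D$, and $D_0$, and we set $\varphi(x_0)=1$.

Let $R$ be the completed local ring of $X$ at $\xi$. Over $R$, the divisor $\mathcal D$ is a disjoint union of pieces $\mathcal D_x$, one for each point $x$ of $D$, and $\mathcal Y$ splits accordingly into pieces $\mathcal Y_x$. For each $x$ we will choose $j_x$ elements of $R$, which we call parameters, that together with $z$ determine the $G$-scheme $\mathcal Y_x$. There are four cases, and the last two occur only when $z(\xi)=0$.

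(a) Suppose that $x\notin|\m|$, $e_x=1$, and $\delta_x=0$. Then $\mathcal Y_x=G\times\Spec R$, and we take $j_x=0$.

(b) Suppose that $x$ is any other point of $D$ outside $|\m|$. In a local parameter at $x$, the divisor $\mathcal D_x$ is defined by a Weierstrass polynomial of degree $e_x$. We take its $j_x=e_x$ lower coefficients as parameters. Along the fiber of $f$, the derivative of this polynomial is a fixed unit times $\dot z+\dot\varphi$, taken mod $e_xx$.

(c) Suppose that $x\in|\m|$ and $\nu_x=\delta_x=0$. Then $\gamma$ is a unit of $R[[t]]$. Since $p\nmid m$, we can use $t\gamma^{1/m}$ as a new coordinate. This shows that $\mathcal D_x\cong\Spec R[[t]]/(z+t^m)$, and $\mathcal Y_x=G\times\mathcal D_x$. We take $j_x=0$.

(d) Suppose that $x$ is any other point of $|\m|$. We apply Lemma \ref{determine} with $\lambda=\delta_x+1$, and we lift $\theta$ by Lemma \ref{lift}. This shows that $\mathcal Y_x$ is $G$-isomorphic over $R$ to
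$$Y\times_C\Spec R[[t]]/(z+t^m\gamma_0).$$
We take the $j_x=\delta_x+1+2\nu_x$ coefficients of $\gamma_0$ as parameters.

Now, let $A=\sum j_xx$. The points in case (b) with $e_x\geq2$ contribute at most $3\kappa$ to its degree by (\ref{ord1}), and each of the other points in case (b) contributes $1\leq\delta_x$. In case (d) we have $j_x\leq2\delta_x+3\nu_x$. So by (\ref{ord2}),
$$\deg A\leq9\kappa+2\deg\dd\leq\frac{9k}{20}+\frac k2<k.$$
Since $\OO(D_0-\m)$ is $k$-nonspecial, a tangent vector $\dot\varphi$ can have any restriction to $A$, even under the constraint $\dot\varphi(x_0)=0$. By case (b) and Lemma \ref{determine}(ii), the parameters therefore have independent differentials along the fiber of $f$. When $z(\xi)=0$, this already holds with $\dot z=0$, so we may add $z$ to the list of parameters and keep the independence.

Consider the affine space whose coordinates are the parameters. The polynomials in (a)--(d) define a finite flat $G$-scheme over its henselization at the image of $\xi$. This spreads out to a $G$-scheme $\mathcal Y_Z$ over an \'etale neighborhood $Z$ of that point. We have constructed a map $\beta:\Spec R\to Z$ that respects the function $z$, along with a $G$-isomorphism $\beta^*\mathcal Y_Z\cong\mathcal Y_R$. Such data form a functor locally of finite presentation. By Theorem \ref{artin}, they exist on an \'etale neighborhood $X'$ of $\xi$, with the differential of $\beta$ at $\xi$ unchanged.

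After shrinking $X'$, the map $(\beta,f):X'\to Z\times B$ is smooth. Since $K_a$ is built from $\mathcal Y$ and $z$, its restriction to $X'$ is pulled back from $Z$. The lemma now follows from Theorem \ref{cycles}(i).
\end{proof}

\section{The Top Cohomology}\label{top}

\begin{theorem}\label{lisse}
The sheaf $\mathcal F_{a,i}$ is lisse on $B$ for all $i\geq2h-\kappa+2$.
\end{theorem}
\begin{proof}
Take a map from a strictly henselian trait to $B$ that sends the closed point to a closed point $b$. Let $X_0$ and $X_{\overline\eta}$ be the special and geometric generic fibers of the pullback of $X$, and let $\Phi$ be the complex of vanishing cycles of $K_a$.

By Lemmas \ref{small} and \ref{product}, the support of $\Phi$ has dimension at most $h-\kappa$. By Theorem \ref{cycles}(ii), the support of $\mathcal H^j(\Phi)$ also has dimension at most $h-j$. Hence $\mathcal H^j(\Phi)$ has no cohomology in degrees above $(h-\kappa)+(h-j)$, and so
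$$H^i(X_0,\Phi)=0\qquad\text{for }i>2h-\kappa.$$
Since $f$ is proper, we have an exact sequence
$$H^{i-1}(X_0,\Phi)\to H^i(X_0,K_a)\to H^i(X_{\overline\eta},K_a)\to H^i(X_0,\Phi).$$
The middle map is thus an isomorphism for $i\geq2h-\kappa+2$.

Every specialization to a closed point of $B$ is realized by such a trait, and every point specializes to a closed point. So all specialization maps of $\mathcal F_{a,i}$ are isomorphisms, which means that it is lisse.
\end{proof}

\section{The Sum $S$}\label{sum}

We now return to $\F_q$. For $b\in B(\F_Q)$, we write $S_Q(b)$ for the value of $S_Q$ on the ray class of $b$. In this section, implied constants may depend on everything except $Q$; none of them will enter the final estimate.

Let $r$ be the number of geometric points of $|\m|$. The order of the ray class group is
$$J(Q)=Q^{\deg\m-r}\prod_{i=1}^{2g}(1-\alpha_i^j)\prod_{i=1}^{r-1}(Q-\zeta_i^j),\qquad Q=q^j,$$
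where the $\alpha_i$ are the Frobenius eigenvalues of $C$ and the $\zeta_i$ are roots of unity. Multiplying out and using (\ref{sizes}), we find that
\begin{equation}\label{J}
J(q^j)=\sum_\omega\pm\,\omega^j,
\end{equation}
where there are at most $4^n$ terms and each $\omega$ is a Weil number of weight at most $2(g+\deg\m-1)=2(n-h)$.

First, we bound $S_Q$ on average.

\begin{lemma}\label{meansq}
If $\rho$ is trivial or $\rho\notin\mathcal X_\m$, then
$$Q^{-n}\sum_{b\in B(\F_Q)}|S_Q(b)|^2\ll Q^{2n-h}.$$
\end{lemma}
\begin{proof}
Extend each character $\chi$ of $\Cl^0_\m$ over $\F_Q$ to a character of $\Cl_\m$ of finite order, extending the trivial character trivially. Since the cover is geometric, $\rho\otimes\chi$ is geometrically irreducible. If it is geometrically trivial, then $\rho$ is one-dimensional and has the same conductor as $\chi$, so $\rho\in\mathcal X_\m$. Under our hypothesis, this happens only when $\rho$ and $\chi$ are both trivial.

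The conductors are bounded independently of $Q$ and $\chi$, so Weil's theorem gives
$$\mathcal E(\chi):=n\sum_{\substack{\deg P=n\\ P\notin|\m|}}\chi(P)\tr\rho(\mathrm{Frob}_P)-\mathbf 1_{\rho=1}\mathbf 1_{\chi=1}Q^n\ll Q^{n/2}.$$
By orthogonality, $S_Q(c')=\sum_\chi\overline{\chi(c')}\,\mathcal E(\chi)$. So
$$\sum_{\deg c'=n}|S_Q(c')|^2=J(Q)\sum_\chi|\mathcal E(\chi)|^2\ll Q^{2(n-h)+n}.$$
Each class contains at most $Q^h$ points of $B(\F_Q)$, and the lemma follows.
\end{proof}

To turn this into a pointwise statement, we use a standard form of the orthogonality of trace functions.

\begin{lemma}\label{orth}
Let $\mathcal G_1,\dots,\mathcal G_s$ be pairwise non-isomorphic, irreducible, pure lisse sheaves on $B$, with $s\geq1$. Let $w$ be the largest of their weights, and let $n_1,\dots,n_s$ be nonzero integers. Then
$$\limsup_{Q\to\infty}\ Q^{-n-w}\sum_{b\in B(\F_Q)}\Big|\sum_in_i\tr(\mathrm{Frob}_b\mid\mathcal G_i)\Big|^2>0.$$
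\end{lemma}
\begin{proof}
Sheaves of smaller weight contribute $o(1)$, so we may assume that all of the weights equal $w$. The complex conjugate of the trace on $\mathcal G_l$ is then $Q^w$ times the trace on $\mathcal G_l^\vee$. By the trace formula and Theorem \ref{weil2}, the expression for $Q=q^j$ equals
$$\sum_{i,l}n_in_l\tr(\mathrm{Frob}_q^j\mid V_{il})+o(1),$$
where $V_{il}$ is the space of geometric coinvariants of $\mathcal G_i\otimes\mathcal G_l^\vee$. The eigenvalues on $V_{il}$ have absolute value 1. A tensor product of irreducible representations in characteristic zero is semisimple, so by Schur's lemma the eigenvalue 1 occurs once if $i=l$ and not at all otherwise. The average of our expression over $j$ therefore tends to $\sum n_i^2>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{onerep}]
By Lemma \ref{trace} and (\ref{J}), the function $S_Q(b)$ is an integer combination of trace functions, with coefficients independent of $Q$. The sheaves involved are the twists of the $\mathcal F_{a,i}$ by the numbers $\omega$, together with $\Ql(-n)$ if $\rho$ is trivial. Put
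$$w_0=2n-\kappa+1.$$
If $i\leq2h-\kappa+1$, the twists of $\mathcal F_{a,i}$ have weights at most $w_0$ by Theorem \ref{weil2}. For larger $i$, they are lisse by Theorem \ref{lisse}, and we break them into pure irreducible constituents. So we can write
$$S_Q(b)=S_Q^{+}(b)+S_Q^{-}(b),$$
where $S_Q^+$ collects the lisse constituents of weight greater than $w_0$ and $S_Q^-$ collects everything else. Since $\kappa\geq2$, the term $\Ql(-n)$ belongs to $S_Q^+$.

By Lemma \ref{bettibound},
\begin{equation}\label{low}
|S_Q^-(b)|\leq4^n\cdot n\cdot2^{356dn}Q^{w_0/2}\leq2^{359dn}Q^{w_0/2}.
\end{equation}
Since $2n-h\leq w_0$, Lemma \ref{meansq} and (\ref{low}) give
$$Q^{-n}\sum_{b\in B(\F_Q)}|S_Q^+(b)|^2\ll Q^{w_0}.$$
By Lemma \ref{orth}, this is only possible if every isomorphism class occurs in $S_Q^+$ with total coefficient zero. So $S_Q^+$ vanishes identically, for every $Q$.

We now take $Q=q$ and choose $b\in B(\F_q)$ in the class $c$. Since $w_0/2\leq n+1-k/40$, the theorem follows from (\ref{low}).
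\end{proof}

This completes the proof of Main Theorem 2.

\section{Intervals, Progressions, and Divisor Classes}\label{apps}

In each application we will have $k\geq\epsilon n/2$. The condition $k\geq\max(40,4\deg\dd)$ then holds for large $n$. If $q\geq2^{10^5d/\epsilon}$ and $\epsilon n\geq300$, we also have
\begin{equation}\label{saving}
2^{360dn}q^{1-k/40}\leq q^{\,0.0036\epsilon n+1-0.0125\epsilon n}\leq q^{-\epsilon n/200}.
\end{equation}

For intervals, let $h$ be as in Main Theorem 1, and take $C=\mathbb P^1$ and $\m=(n-h+1)\infty$. The effective divisors in the ray class of $f_0$ are the divisors of zeros of the elements of $I(f_0,h)$. We have $|\Cl^0_\m|=q^{n-h}$. The set $\mathcal X_\m$ is the character group of $\mathrm{Gal}(E_0/\F_q(T))$, so $\Delta(c,\Gamma)=\Delta$. Finally, $L(-\m^\sharp)$ has degree at least $h-2$, so it is $(h-1)$-nonspecial. Main Theorem 2 and (\ref{saving}) now give Main Theorem 1.

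For progressions, take $C=\mathbb P^1$ and let $\m$ be the sum of $\infty$ and the divisor of zeros of $M$. The ray classes of degree $n$ correspond to the reduced residue classes mod $M$, and $|\Cl^0_\m|=\phi(M)$. The bundle $L(-\m^\sharp)$ has degree $n-\deg M^\sharp-1$, so we can take $k=n-\deg M^\sharp\geq\epsilon n$. This proves Corollary \ref{prog}.

For divisor classes, take $Y=C$, and let $L$ be the given class. The hypothesis forces $g\leq n$, so by Weil's theorem $C$ has a closed point $x$ of degree $O(\log n)$, with an absolute constant. For large $n$, the bundle $L(-x)$ is $\lceil\epsilon n/2\rceil$-nonspecial. We apply Main Theorem 2 with $\m=x$ to each ray class above $L$ and add the results. Since $x$ is not itself a prime of degree $n$, this counts every prime in the class, which proves Corollary \ref{class}.

\begin{thebibliography}{[BGKS]}

\bibitem[Ar]{Ar} M. Artin, Algebraic approximation of structures over complete local rings, Publ. Math. IH\'ES 36 (1969), 23--58.

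\bibitem[BO]{BO} A. Balog and K. Ono, The Chebotarev density theorem in short intervals and some questions of Serre, J. Number Theory 91 (2001), 356--371.

\bibitem[BBR]{BBR} E. Bank, L. Bary-Soroker, and L. Rosenzweig, Prime polynomials in short intervals and in arithmetic progressions, Duke Math. J. 164 (2015), 277--295.

\bibitem[BF]{BF} E. Bank and T. Foster, Primes in short intervals on curves over finite fields, arXiv:1701.06822.

\bibitem[BGKS]{BGKS} L. Bary-Soroker, O. Gorodetsky, T. Karidi, and W. Sawin, Chebotarev density theorem in short intervals for extensions of $\F_q(T)$, Trans. Amer. Math. Soc. 373 (2020), 597--628.

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, and P. Deligne, Faisceaux pervers, Ast\'erisque 100 (1982).

\bibitem[De77]{De1} P. Deligne, Cohomologie \'etale (SGA $4\frac12$), Lecture Notes in Mathematics 569, Springer-Verlag, Berlin (1977).

\bibitem[De80]{De2} P. Deligne, La conjecture de Weil II, Publ. Math. IH\'ES 52 (1980), 137--252.

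\bibitem[Ho]{Ho} C. Hooley, On the number of points on a complete intersection over a finite field, with an appendix by N. M. Katz, J. Number Theory 38 (1991), 338--358.

\bibitem[Ka]{Ka} N. M. Katz, Sums of Betti numbers in arbitrary characteristic, Finite Fields Appl. 7 (2001), 29--44.

\bibitem[LO]{LO} J. C. Lagarias and A. M. Odlyzko, Effective versions of the Chebotarev density theorem, in Algebraic Number Fields, Academic Press, London (1977), 409--464.

\bibitem[Ro]{Ro} B. Rodgers, Arithmetic functions in short intervals and the symmetric group, Algebra Number Theory 12 (2018), 1243--1279.

\bibitem[Sa21]{Sa1} W. Sawin, Square-root cancellation for sums of factorization functions over short intervals in function fields, Duke Math. J. 170 (2021), 997--1026.

\bibitem[Sa24]{Sa2} W. Sawin, Square-root cancellation for sums of factorization functions over squarefree progressions in $\F_q[t]$, Acta Math. 233 (2024), 285--418.

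\bibitem[SS]{SS} W. Sawin and M. Shusterman, On the Chowla and twin primes conjectures over $\F_q[T]$, Ann. of Math. 196 (2022), 457--506.

\bibitem[To]{To} J.-C. Tougeron, Id\'eaux de fonctions diff\'erentiables I, Ann. Inst. Fourier 18 (1968), 177--240.

\bibitem[We]{We} A. Weil, Sur les courbes alg\'ebriques et les vari\'et\'es qui s'en d\'eduisent, Hermann, Paris (1948).

\end{thebibliography}

\end{document}
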